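# Optimal stopping with a horizon-free number of simulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal stopping (OS) problems with long horizons and path-dependent dynamics are often accessible only through a simulator. For bounded rewards and horizon $T$, Chen and Goldberg showed that $\exp(O(\epsilon^{-2}))\,T^{O(1/\epsilon)}$ simulated trajectories suffice for accuracy $\epsilon$. Must the number of trajectories grow with the horizon at all?

We prove that it need not. For every process, horizon and dimension, $\exp(\log^{O(1)}(1/\epsilon))$ trajectories suffice, both for the optimal value and for each decision of a near-optimal policy. We also prove that every horizon-free bound for the value is at least $\exp(\Omega(\log^2(1/\epsilon)))$. The horizon-free simulation complexity of OS is therefore quasi-polynomial, and not polynomial. The main tool is a nonlinear formula that inverts the potential operator of a Markov chain using only polylogarithmically many nested applications of it.

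## 1. Introduction

### 1.1 Overview of problem

In discrete-time OS, one watches a random process for at most $T$ periods and chooses, using only the past, when to collect the current reward. In applications such as Bermudan option pricing under rough volatility, the relevant state is the entire history. Dynamic programming is then out of reach. The model is instead used through a simulator that completes a given history to a full trajectory.

Chen and Goldberg [3, Theorem 3] proved that, for rewards in $[0,1]$, of order $\exp(100\epsilon^{-2})\,T^{8/\epsilon}$ simulator calls determine the value within $\epsilon$. Their algorithm restarts the simulator at every date of a sampled trajectory. Any method that does this even once makes about $T$ calls. By contrast, a given stopping rule can be evaluated from $O(\epsilon^{-2})$ trajectories, however long they are. We ask whether optimizing over rules also admits a bound free of $T$.

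### 1.2 Main contributions

**A horizon-free algorithm.** Under the assumptions of [3, Theorem 3], we remove $T$ from the number of calls and reduce the dependence on $1/\epsilon$ from exponential to quasi-polynomial (Theorems 3 and 4). The horizon enters the running time only through the cost of generating and reading one trajectory.

**A quasi-polynomial lower bound.** The natural next hope is a horizon-free bound polynomial in $1/\epsilon$. We show that none exists (Theorem 5).

**Inversion theory.** One trajectory gives an unbiased sample of a certain potential operator, whose mass does not depend on $T$. We reduce OS to $O(\log^2(1/\epsilon))$ linear equations in this operator (Theorem 1), and solve each with polylogarithmic nesting (Theorem 2).

### 1.3 Limitations and additional literature review

**Limitations.** The exponent of the logarithm in our upper bound is large, and the algorithm is not practical. We do not determine the best exponent. The lower bound concerns black-box access and uses extremely long horizons, so it does not exclude bounds polynomial in $1/\epsilon$ that also grow with $T$.

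**Earlier algorithms.** Multilevel estimators [14, 10, 9] achieve nearly $\epsilon^{-2}$ calls when the horizon is constant. The lookahead estimator of [1] costs $\exp(O(T+\log(1/\epsilon)))$. Mesh methods [2] require transition densities. To our knowledge, no earlier bound for general processes is independent of $T$.

**Borrowed ideas.** Theorem 1 uses Newton path-following for an exponential penalty, a relative of entropy-regularized stopping [5]. Theorem 2 uses the discrete Tanaka formula and exponentiated gradient descent [7] in its hyperbolic form [6]. Updating until no test correlates with the error is the method of [12]. Ramsey arguments for query lower bounds go back at least to [13], and appear in stopping problems in [4].

### 1.4 Organization

Section 2 fixes the model. Section 3 develops the theory, Section 4 the algorithms, and Section 5 the lower bound. Section 6 concludes. Appendices A and B prove Theorems 2 and 5.

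## 2. Problem Formulation

### 2.1 Formulation of problem and notation

Let $Y_1,\dots,Y_T$ be a process in $\mathbb R^D$ with rewards $Z_t=g_t(Y_1,\dots,Y_t)$. We seek $\mathrm{OPT}=\sup_\tau E[Z_\tau]$, over stopping times in $\{1,\dots,T\}$.

A *history* is a sequence $v=(y_1,\dots,y_t)$ with $0\le t\le T$, and $o$ is the empty history. We view $Z$ as a function of the history, with $Z(o)=0$. Let $\Pi$ be the one-step transition kernel on histories, equal to zero at time $T$. The value function satisfies $V=\max(Z,\Pi V)$ and $V(o)=\mathrm{OPT}$.

All functions are bounded and measurable. In a product of operators, a function acts by multiplication. Measures act on kernels from the left. We write $[x]_a^b$ for $x$ clipped to $[a,b]$, and $[x]=[x]_0^1$. Constants in $O(\cdot)$ are absolute.

### 2.2 Assumptions

**Assumption 1.** All rewards lie in $[0,1]$.

**Assumption 2.** Given a history, one *call* to the simulator returns an independent conditional continuation up to time $T$, at cost $C_{\rm sim}$. Evaluating one reward costs $C_{\rm rew}$.

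These are the boundedness and simulator assumptions of [3]. Arithmetic operations, exponentials, logarithms and uniform random draws have unit cost.

## 3. Theory

### 3.1 A record representation of OPT

**Simple intuition.** There is no reason to stop if an equally good reward is sure to come later. The gain from stopping is thus controlled by the chance that the current reward is never matched again. On a sampled trajectory, the dates at which this happens are visible without further simulation.

**The record operator.** Fix an integer $m\ge2$ and round all rewards down to $\{0,1/m,\dots,(m-1)/m\}$. This changes the value of every policy by at most $1/m$. Until the end of Section 4, $Z$ and $V$ refer to the rounded problem.

A history on a trajectory is a *record* if all later rewards are strictly smaller. In particular, the final history is a record. Let $a(v)$ be the conditional probability, given $v$, that $v$ is a record. Put $\Gamma=(I-\Pi)^{-1}a$. By the tower property,

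$$\Gamma f(v)=E_v\sum_{w\text{ a record at or after }v}f(w).\tag{1}$$

**Lemma 1.** *We have $\Gamma1\le m$ and $K:=V-\Pi V\le a$.*

*Proof.* Rewards at successive records strictly decrease, so there are at most $m$ records. From $v$, waiting for the next reward that is at least $Z(v)$ shows $\Pi V\ge(1-a)Z$. Hence $K=(Z-\Pi V)^+\le a$. ∎

Thus $V=\Gamma k$ for some function $k$ with values in $[0,1]$. We will approximate $V$ by functions of this form. Errors are measured in the norm $\|\cdot\|$ of $L^1(\pi)$, where

$$\pi=\sum_{j\ge1}(2m)^{-j}\delta_o\Gamma^j.$$

This measure has mass at most one, and

$$\pi\Gamma\le2m\pi,\qquad \delta_o\Gamma\le2m\pi.\tag{2}$$

### 3.2 Approximation guarantees from few linear equations

Call a nonnegative kernel $G$ *$\mu$-admissible* if $G1\le\mu$, $\pi G\le\mu\pi$, and $G=(I-P)^{-1}$ for a nonnegative kernel $P$ with $P1\le1$ and $\pi P\le\pi$.

**Lemma 2.** *Let $H$ be a function with values in $[H_-,H_+]\subset(0,\infty)$. Then $G=H_+(1/H+\Gamma)$ is $\mu$-admissible with $\mu=H_+(1/H_-+2m)$. If $(1/H+\Gamma)f=z$, then $\|\Gamma f\|_\infty\le\|z\|_\infty$.*

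*Proof.* The operator $(I-\Pi+aH)^{-1}$ is nonnegative, by its finite expansion in powers of $(1+aH)^{-1}\Pi$. Put $\Gamma_H=(I-\Pi+aH)^{-1}a$. Since $(I-\Pi)1\ge0$, we have $\Gamma_HH1\le1$. The resolvent identity

$$\Gamma-\Gamma_H=\Gamma H\Gamma_H=\Gamma_HH\Gamma$$

gives $(1/H+\Gamma)^{-1}=H-H\Gamma_HH$ and $\Gamma f=\Gamma_HHz$. This proves the last claim.

It also gives $G^{-1}=I-P$, where

$$P=(1-H/H_+)+H\Gamma_HH/H_+.$$

This kernel is nonnegative and $P1\le1$. As $\pi=\pi'\Gamma$ for a nonnegative measure $\pi'$, we have $\pi H\Gamma_H\le\pi$, and so $\pi P\le\pi$. The bounds on $G$ follow from Lemma 1 and (2). ∎

Set $c_0=1/16$, $B=\lceil2\log m\rceil$, and $\eta_i=16m(1+c_0/B)^{-i}$. Let $i_*$ be the first index with $(B+1)\eta_{i_*}\le1/m$, so $i_*=\Theta(\log^2m)$. For a positive function $k$, define

$$x_i(k)=\frac{Z-\Gamma k}{\eta_i}-\log k,\qquad r_i(k)=[x_i(k)]_{-c_0}^{c_0}.$$

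Starting from $k_0=1$, let

$$k_{i+1}=k_i+(\eta_i/k_i+\Gamma)^{-1}\big(\eta_i\,r_i(k_i)\big).\tag{3}$$

**Theorem 1.** *For $i\le i_*$, we have $e^{-i_*}\le k_i\le2$. Moreover, $|\Gamma k_{i_*}(o)-V(o)|\le2/m$.*

*Proof.* Write $x_i=x_i(k_i)$ and $r_i=r_i(k_i)$. We show inductively that, at every history,

$$x_i\le c_0,\qquad\text{and either }x_i\ge-c_0\text{ or }k_i\le e^{-B}.\tag{4}$$

This holds for $i=0$.

First, (4) implies $U:=\Gamma k_i\ge V-c_0\eta_i$. To see this, use $U=\Pi U+ak_i$ and induct backward in time, so that $\Pi U\ge\Pi V-c_0\eta_i$. Where $U\ge Z-c_0\eta_i$, the claim follows from $U\ge\Pi U$. Elsewhere $x_i\le c_0$ forces $k_i\ge1$, and the claim follows from Lemma 1. Combining this bound with (4) gives $\log k_i\le2c_0$.

Now write $k_{i+1}=k_i(1+s)$. By (3), $s=r_i-\Gamma(k_is)/\eta_i$. By Lemma 2, $|\Gamma(k_is)|\le c_0\eta_i$. Thus $|s|\le2c_0$, and $s\le0$ wherever $x_i<-c_0$. With $\beta=c_0/B$, direct substitution gives

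$$x_{i+1}=(1+\beta)\big(x_i-r_i+s-\log(1+s)\big)+\beta\log k_{i+1}.$$

Here $x_i-r_i\le0$, $\;0\le s-\log(1+s)\le4c_0^2$, and $\log k_{i+1}\le4c_0$. Hence $x_{i+1}\le12c_0^2\le c_0$.

Where $x_i<-c_0$, we have $k_{i+1}\le k_i\le e^{-B}$. Elsewhere $x_i=r_i$, so $x_{i+1}\ge\beta\log k_{i+1}$. This is at least $-c_0$ unless $k_{i+1}<e^{-B}$. We have proved (4), and also $(7/8)^i\le k_i\le2$.

Finally, take $i=i_*$. By (4), $k_i\le e^{-B}$ wherever $U>Z+(B+1)\eta_i$. Stop at the first history where this last inequality fails, or at $T$ if there is none. Optional stopping in $U=\Pi U+ak_i$ gives

$$U(o)\le V(o)+(B+1)\eta_i+me^{-B}\le V(o)+2/m.$$

The lower bound on $U(o)$ was proved above. ∎

### 3.3 Solving the equations with few nested expectations

Each step of (3) requires an inverse, whereas (1) only lets us apply $\Gamma$. The next theorem bridges this gap.

A *formula* is an expression built from input functions and constants, using a given kernel and the pointwise operations $+,-,\times,/,\max,\min,\exp,\log$. Its *depth* is the height of its expression tree. It is *$\Lambda$-tame* if every subexpression is bounded in absolute value by $\Lambda$, and every denominator and argument of a logarithm is at least $1/\Lambda$.

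**Theorem 2 (Inversion).** *Let $\mu\ge2$, $\varepsilon_0\in(0,1/2)$ and $L=\log(\mu/\varepsilon_0)$. There is an explicit random formula $\mathsf{Solve}$ of depth $L^{O(1)}$, whose law depends only on $\mu$ and $\varepsilon_0$, with the following property. For every $\mu$-admissible kernel $G$ and input $z$ with $\|G^{-1}z\|_\infty\le1$, each realization is $\exp(L^{O(1)})$-tame, and*

$$E\|\mathsf{Solve}(z)-G^{-1}z\|\le\varepsilon_0.$$

**Intuition.** We know $Gf$ and want $f$. If we knew $G(Wf)$ for a weight $W$ that is positive at $v$ and negligible after $v$, we could read off $f(v)$. Tanaka's formula lets us restrict $f$ to a level set of a known potential, with an error equal to a local time. That local time is bounded by a correlation between the level set and the unknown part of $f$. If it is large, we learn about $f$, and this cannot happen many times. If it is small, we can localize further. Appendix A gives the proof.

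## 4. Horizon-free Algorithms and their analysis

### 4.1 High-level description of algorithms

**Algorithm $\mathcal A$ (value).**

1. Round the rewards with $m=\lceil20/\epsilon\rceil$ and set $\hat k_0=1$.
2. For $i<i_*$, form the formula
$$\hat k_{i+1}=\big[\hat k_i+\mathsf{Solve}(2r_i(\hat k_i))\big]_{e^{-i_*}}^{2},$$
using an independent copy of $\mathsf{Solve}$ with kernel $G=2/\hat k_i+2\Gamma/\eta_i$.
3. Estimate $\Gamma\hat k_{i_*}(o)$ by nested simulation, restarting only at records.
4. Return the median of $O(1+\log(1/\delta))$ independent runs.

**Algorithm $\mathcal A'$ (policy).** Use the same rounding. At the current history $v$, before time $T$, make $m$ calls. If $v$ is a record on none of the continuations, continue. Otherwise estimate $\Pi V(v)$ by $\mathcal A$, with accuracy $1/m$ and failure probability $m^{-3}$. Stop if the estimate is at most $Z(v)+1/m$.

### 4.2 Algorithmic analysis and complexity guarantees

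Let $N(\epsilon)=\exp\big(\log^{c_1}(3/\epsilon)\big)$, where $c_1$ is a sufficiently large absolute constant.

**Theorem 3 (Optimal value approximation).** *Under Assumptions 1 and 2, for all $T,D$ and $\epsilon,\delta\in(0,1)$, Algorithm $\mathcal A$ returns $X$ with*

$$P(|X-\mathrm{OPT}|\le\epsilon)\ge1-\delta.$$

*It makes at most $N(\epsilon)(1+\log(1/\delta))$ simulator calls. Its running time is at most this bound times $C_{\rm sim}+T(C_{\rm rew}+1)$.*

**Theorem 4 (Optimal stopping policy).** *Under the same assumptions, Algorithm $\mathcal A'$ implements a randomized stopping time with expected reward at least $\mathrm{OPT}-\epsilon$. Each decision uses at most $N(\epsilon)$ calls.*

**Remark (unbounded rewards).** Suppose that rewards are nonnegative and $E[M^2]\le\gamma_0E[M]^2$, where $M=\max_tZ_t$. The proof of [3, Theorem 5] truncates at $(27/2)^2\gamma_0^3\epsilon^{-2}E[M]$. This reduces relative accuracy $\epsilon$ to additive accuracy $8\epsilon^3/(27^3\gamma_0^4)$ for rewards in $[0,1]$. Given that truncation level, Theorem 3 yields a horizon-free bound quasi-polynomial in $\gamma_0/\epsilon$.

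### 4.3 Proofs of algorithmic results

**Lemma 3.** *Consider a $\Lambda$-tame formula of depth $d$ in $\Gamma$ and $Z$, with $\Lambda\ge m$. For any integer $J\ge1$, its value at any history can be estimated with expected absolute error at most $(3\Lambda^3)^d\Lambda^2/\sqrt J$, using at most $(2mJ)^d$ calls.*

*Proof.* Evaluate recursively with fresh randomness. For a pointwise operation, clip the estimated arguments to the ranges guaranteed by tameness. For $\exp$ this range is $[-\Lambda,\log\Lambda]$. On these ranges each operation is $\Lambda^3$-Lipschitz in each argument.

For $\Gamma\psi$, make $J$ calls, estimate $\psi$ at each record, and average the sums in (1). Each exact sum is bounded by $m\Lambda$.

The largest expected error $e_d$ at depth $d$ therefore satisfies $e_0=0$ and $e_d\le2\Lambda^3e_{d-1}+\Lambda^2/\sqrt J$. Each evaluation makes at most $J$ calls and at most $mJ$ recursive evaluations. Both bounds follow. ∎

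*Proof of Theorem 3.* Let $k$ take values in $[e^{-i_*},2]$. By Lemma 2, $G=2/k+2\Gamma/\eta_i$ is $e^{O(i_*)}$-admissible. The increment in (3) is $f=G^{-1}(2r_i(k))$, and the same lemma gives $|f|\le2c_0k\le1$. Thus Theorem 2 applies in step 2.

If $k'$ is another such function, with increment $f'$, then

$$f-f'=G^{-1}\big(2r_i(k)-2r_i(k')-(2/k-2/k')f'\big).$$

The operator $G^{-1}$ has norm at most 2 on $L^1(\pi)$. With (2), this shows that the clipped update is $e^{O(i_*)}$-Lipschitz. A choice $\varepsilon_0=\exp(-\Theta(i_*^2))$ therefore ensures $E\|\hat k_{i_*}-k_{i_*}\|\le m^{-3}$. By (2),

$$E|\Gamma\hat k_{i_*}(o)-\Gamma k_{i_*}(o)|\le1/m.$$

Depths add, up to constant factors, under the substitutions in step 2. Hence $\Gamma\hat k_{i_*}$ has depth $\log^{O(1)}m$ and is $\exp(\log^{O(1)}m)$-tame. By Lemma 3 it can be estimated with expected error $1/m$ using $\exp(\log^{O(1)}m)$ calls. Apart from reading trajectories, the number of operations has the same form.

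Adding the errors from rounding and Theorem 1, one run has expected error at most $5/m\le\epsilon/4$. It succeeds with probability at least $3/4$, by Markov's inequality. Hoeffding's inequality gives the claim for the median. ∎

*Proof of Theorem 4.* The bound on calls follows from Theorem 3, after enlarging $c_1$. For the policy's stopping time $\tau$, the Doob decomposition gives

$$V(o)-E Z_\tau=E(V-Z)_\tau+E\sum_{t<\tau}K_t.$$

At a given history, an estimate is requested with probability $\varphi=1-(1-a)^m\le ma$. The expected number of requests is at most $m^2$, so some estimate fails with probability at most $1/m$. Stopping on an accurate estimate implies $V-Z\le2/m$. The first term is thus at most $3/m$.

Where $K>0$, the stopping probability $p$ is at least $\varphi(1-m^{-3})$. By Lemma 1 and $\varphi\ge ma(1-a)^{m-1}$,

$$K(1-p)\le a(1-a)^m+\varphi m^{-3}\le2\varphi/m\le3p/m.$$

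The expected sum of $p$ over the histories visited is at most one. So the second term is also at most $3/m$. Including rounding, the loss is at most $7/m\le\epsilon$. ∎

## 5. A Quasi-polynomial Lower Bound

The notation of this section and Appendix B is independent of that in Sections 3 and 4.

### 5.1 Basic setup

Fix a large integer $n$ and let $\gamma=2^{-n}$. The states are pairs $(j,s)$ with $0\le j\le n$ and $s=\pm1$. Define a substochastic matrix $J$ as follows. From $(j,s)$ it puts mass $3^{-i}$ on $(j-i,(-1)^{i+1}s)$, for $1\le i\le j$. It spreads further mass uniformly over all states, so that the row sum is $1-\gamma$. This further mass is at least $1/4$.

Call $(n,+1)$, $(n,-1)$ and $(0,+1)$ *good*, and let $\chi$ be the indicator of the good states. For $h\in(0,1)$, consider the chain with kernel $(1-h)I+hJ$, which is killed with probability $h\gamma$ at each step. The reward is $1/2$ while it is alive. After a killing from state $x$, the reward is $\chi(x)$ forever.

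**Lemma 4.** *The optimal values from $(n,+1)$ and $(n,-1)$ differ by at least $6^{-n}/2$. At both states it is optimal to continue.*

*Proof.* For $n\ge8$, each row of $J$ gives the good states mass at most $1/3+3/(2n+2)\le1/2$. Define $u=1+Ju$ on good states and $u=0$ elsewhere. Then $1\le u\le2$ on good states, and $Ju\le1$ everywhere. It follows that $v=(1+\gamma u)/2$ solves

$$v=\max\big(\tfrac12,\;h\gamma\chi+hJv+(1-h)v\big).$$

This Bellman equation is a contraction, so $v$ is the value. It exceeds $1/2$ on good states. Finally, $|u(n,+1)-u(n,-1)|=3^{-n}u(0,+1)\ge3^{-n}$. ∎

The state at killing has kernel $R=\gamma(I-J)^{-1}$. Restarting only from such states reveals very little about the initial sign.

**Lemma 5.** *Fix a rooted tree with $Q$ non-root vertices, each carrying a bit. Give the root state $x$, and generate the other states along the edges by $R$. Let $\mathcal L(x)$ be the probability that $\chi$ matches the bit at every non-root vertex. Then*

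$$\left|\log\frac{\mathcal L(n,+1)}{\mathcal L(n,-1)}\right|\le Q\big(16(n+1)\gamma\big)^n.$$

*Proof.* Write $\Delta_j\psi=\psi(j,+1)-\psi(j,-1)$. The definition of $J$ gives $\Delta_j(I-J)\psi=\sum_{i=0}^j(-1/3)^i\Delta_{j-i}\psi$. Inverting this relation,

$$\Delta_jR\psi=\gamma\big(\Delta_j\psi+\tfrac13\Delta_{j-1}\psi\big),\qquad j\ge1.\tag{5}$$

Every entry of $J$, and hence of $R$, is at least $1/(8(n+1))$.

Let $\mathcal L_v$ be the likelihood of the bits strictly below a vertex $v$. Then $\mathcal L_v=\prod_cR\psi_c$ over its children $c$, where $\psi_c=\mathbf 1\{\chi=\text{bit of }c\}\mathcal L_c$. Put $d_0(v)=1$ and $d_j(v)=|\Delta_j\log\mathcal L_v|$ for $j\ge1$.

Since $\chi$ ignores the sign when $j\ge1$, we have $|\Delta_j\psi_c|\le d_j(c)\max\psi_c$ for all $j$. Also $R\psi_c\ge\max\psi_c/(8(n+1))$. With $\beta=8(n+1)\gamma\le1/2$, equation (5) gives

$$d_j(v)\le\beta\sum_c\big(d_j(c)+d_{j-1}(c)\big).$$

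By induction from the leaves, for $j\ge1$, $d_j(v)$ is at most $(2\beta)^j$ times the number of vertices strictly below $v$. ∎

### 5.2 Main result

**Theorem 5.** *There is $c_2>0$ such that the following holds for every small enough $\epsilon$ and every $T\ge T_0(\epsilon)$. Suppose that an algorithm estimates $\mathrm{OPT}$ within $\epsilon$, with probability at least $2/3$, on all instances with horizon $T$, dimension 2 and rewards in $\{0,\frac12,1\}$. Then its worst-case number of calls exceeds $\exp(c_2\log^2(1/\epsilon))$.*

The algorithm may be adaptive, know the reward functions, and compute without limit. It may also restart at any date, which Lemma 5 does not cover. In Appendix B we insert waiting periods between the steps of the chain, chosen by Ramsey theory, so that this freedom is useless.

## 6. Conclusion

The number of conditional trajectories needed for OS is bounded independently of the horizon and dimension. The best such bound lies between $\exp(c_2\log^2(1/\epsilon))$ and $\exp(\log^{c_1}(3/\epsilon))$. Two questions remain.

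**The exponent.** Is the lower bound tight? A much shallower inversion formula would be a first step.

**Intermediate regimes.** How slowly can the number of calls grow with $T$ if it must be polynomial in $1/\epsilon$?

## References

1. D. Belomestny (2026). The cost of solving a discounted Bellman equation at one state. arXiv:2612.24076.
2. D. Belomestny, M. Kaledin, J. Schoenmakers (2020). Semitractability of optimal stopping problems via a weighted stochastic mesh algorithm. *Math. Finance* 30.
3. Y. Chen, D. A. Goldberg (2026). Polynomial-time algorithm for optimal stopping with fixed accuracy. *Stochastic Systems*. Theorem numbers refer to arXiv:1807.02227.
4. J. Correa, P. Dütting, F. Fischer, K. Schewior (2019). Prophet inequalities for i.i.d. random variables from an unknown distribution. *ACM EC*.
5. J. Dianetti, G. Ferrari, R. Xu (2024). Exploratory optimal stopping: a singular control formulation. Preprint.
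6. U. Ghai, E. Hazan, Y. Singer (2020). Exponentiated gradient meets gradient descent. *ALT*.
7. J. Kivinen, M. Warmuth (1997). Exponentiated gradient versus gradient descent for linear predictors. *Inform. Comput.* 132.
8. K. Milliken (1975). Ramsey's theorem with sums or unions. *J. Combin. Theory A* 18.
9. Y. Sun, G. Wang, J. Blanchet (2026). Optimal quantum speedups for repeatedly nested expectation estimation. arXiv:2602.08120.
10. Y. Syed, G. Wang (2023). Optimal randomized multilevel Monte Carlo for repeatedly nested expectations. *ICML*.
11. A. Taylor (1976). A canonical partition relation for finite subsets of $\omega$. *J. Combin. Theory A* 21.
12. L. Trevisan, M. Tulsiani, S. Vadhan (2009). Regularity, boosting, and efficiently simulating every high-entropy distribution. *CCC*.
13. A. Yao (1981). Should tables be sorted? *J. ACM* 28.
14. Z. Zhou, G. Wang, J. Blanchet, P. Glynn (2023). Unbiased optimal stopping via the MUSE. *Stochastic Process. Appl.* 166.

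## Appendix A. Proof of Theorem 2

Write $A=G^{-1}=I-P$. In both the $L^1(\pi)$ and supremum norms, $A$ has norm at most 2 and $G$ has norm at most $\mu$. Also $GW=W+PGW\ge W$ for $W\ge0$.

**Lemma 6.** *There is a random formula $\mathsf{Half}$, with depth and tameness as in Theorem 2, such that whenever $f=Az_0$ satisfies $|f|\le2$,*

$$E\|f-\mathsf{Half}(z_0)\|\le\tfrac12\|f\|+\varepsilon_0/4.$$

To deduce Theorem 2, set $u_0=0$ and $u_{i+1}=[u_i+\mathsf{Half}(z-Gu_i)]_{-1}^1$, using independent copies. Clipping does not increase the error, so $E\|Az-u_i\|\le2^{-i}+\varepsilon_0/2$. Thus $O(L)$ iterations suffice. The rest of this appendix proves Lemma 6.

### A.1 Additional notation

Let $q\ge2+\log\mu$ be an integer and $C_0$ a large absolute constant, both chosen below. Put

$$\nu=2^{-q},\qquad n=2q,\qquad M=2(2q+1)(n+1),\qquad R=512n^2Mq,$$

$$\alpha=2^{-R}\nu,\qquad\beta_r=2^q(8\mu)^r,\qquad\Sigma=\operatorname{arcsinh}(\beta_R/\alpha),\qquad N=\lceil C_0R\Sigma\rceil^2.$$

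The numbers $M,R,\Sigma,N$ are bounded by polynomials in $q$.

The formula maintains an output $u$ and a list of *parts* $(W,z)$. These satisfy $W>0$, $\sum W\le1$ and $z_0=Gu+\sum z$. Initially $u=0$ and the only part is $(1,z_0)$. Define the *defect* and the *remaining weight* by

$$\mathcal D=\sum\|Az-Wf\|,\qquad\mathcal W=\int|f|\sum W\,d\pi.$$

Since $f-u=\sum Az$,

$$\|f-u\|\le\mathcal D+\mathcal W.\tag{6}$$

### A.2 Cuts

Fix a part $(W,z)$ and a function $h$, which serves as a guess for $Az$. Let $\xi=z-Gh$. A *cut* is specified by a sign $\sigma$, a number $c>0$ and a function $\psi\ge-\nu W$. Associate with it

$$\zeta=\sigma\xi-G\psi,\qquad w=\left[\frac{\zeta}{c\,GW}\right],\qquad F=w\zeta-\tfrac c2w^2GW,$$

$$\kappa=\int\sigma w(Az-h)\,d\pi+\nu\|W\|.$$

**Lemma 7.** *The function $\ell=wA\zeta-\frac c2w^2W-AF$ is nonnegative, and $\|\ell\|\le\kappa$. In particular $\kappa\ge0$. Moreover,*

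$$z^w:=\sigma F+G\big(wh+\sigma w\psi+\sigma\tfrac c2w^2W\big)$$

*satisfies $Az^w=wAz-\sigma\ell$.*

*Proof.* For $0<s<1$, let $\zeta_s=\zeta-sc\,GW$. Then $\zeta_s>0$ exactly when $s<w$. Hence $F=\int_0^1\zeta_s^+\,ds$, and

$$\ell=\int_0^1\big(\mathbf 1_{\zeta_s>0}A\zeta_s-A(\zeta_s^+)\big)ds=\int_0^1\big(P(\zeta_s^+)-\mathbf 1_{\zeta_s>0}P\zeta_s\big)ds\ge0.$$

Since $F\ge0$ and $\pi P\le\pi$, we have $\int AF\,d\pi\ge0$. Thus $\|\ell\|\le\int wA\zeta\,d\pi$. Both remaining claims follow by substituting $A\zeta=\sigma(Az-h)-\psi$. ∎

We use the following cuts. For each sign $\sigma$ and each $\theta\in\{2^{-q},2^{-q+1},\dots,2^q\}$, put $c_i=2^{-i}\theta$ and $\psi_0=-\nu W$. For $0\le i\le n$, define

$$\rho_i=\frac{\sigma\xi-G\psi_i}{c_i\,GW},\qquad w_i=[\rho_i],\qquad\psi_{i+1}=\psi_i+c_{i+1}w_iW.$$

The *standard cuts* are $(\sigma,c_i,\psi_i)$ for $0\le i\le n$, together with $(\sigma,2c_n,\psi_n)$. There are at most $2M$ in all. Writing $\bar w=G(wW)/GW$, we have

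$$\rho_{i+1}=2\rho_i-\bar w_i.\tag{7}$$

### A.3 Moves

There are $M$ *moves*, indexed by $(\sigma,\theta,i)$ with $0\le i\le n$.

- **Split ($i<n$).** Let $p=\frac14+\frac12w_i$. Replace the part by the two parts $(pW,\;\frac14z+\frac12z^{w_i})$ and $((1-p)W,\;\frac34z-\frac12z^{w_i})$.
- **Extract ($i=n$).** Let $b=[\rho_n]-[\rho_n/2]\in[0,\frac12]$ and $y=b(h+\sigma\psi_n)$. Add $y$ to $u$, and replace the part by $((1-b)W,\;z-Gy)$.

Both moves preserve the conditions in A.1. Let $\bar\kappa$ be the average of $\kappa$ over the standard cuts. Define the pointwise potential

$$\Phi(W)=W\big(1+\log(GW/W)\big)\ge W,$$

with $\Phi(W)=0$ where $W=0$.

**Lemma 8.**

*(i) A uniformly random move increases the defect by at most $2\bar\kappa+2\mu\nu\|W\|$ in expectation.*

*(ii) No move increases $\sum\Phi(W)$ at any point. At each point where $|\xi|\le2^{q-3}GW$, some move decreases it by at least $W/(128n^2)$.*

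*Proof.* (i) After a split, the two errors are

$$p(Az-Wf)-\sigma\ell/2\quad\text{and}\quad(1-p)(Az-Wf)+\sigma\ell/2.$$

So the defect grows by at most the $\kappa$ of the cut used.

For an extraction, take the cuts $(\sigma,c_n,\psi_n)$ and $(\sigma,2c_n,\psi_n)$, and mark the second with primes. They share the same $\zeta$. The integral form of $F$ gives $0\le F-F'\le c_nGW/2$, and

$$\sigma(bAz-y)=bA\zeta=\ell-\ell'+A(F-F')+c_n\big(\tfrac12w^2-w'^2\big)W.$$

Since $c_n\le\nu$, this has norm at most $\kappa+\kappa'+2\mu\nu\|W\|$. The new error is $(1-b)(Az-Wf)+(bAz-y)$. Each standard cut is used by exactly one move, so averaging proves (i).

(ii) For any function $p$ with values in $[0,1]$,

$$\Phi(W)-\Phi(pW)-\Phi((1-p)W)=W\,\mathrm{KL}(p\,\|\,\bar p)\ge2W(p-\bar p)^2,$$

where $\mathrm{KL}$ is binary relative entropy and the bound is Pinsker's inequality. A split therefore decreases the potential by at least $W(w_i-\bar w_i)^2/2$. An extraction decreases it by at least $\Phi(bW)\ge bW$.

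At a point where $|\xi|\le2^{q-3}GW$, choose $\sigma$ with $\sigma\xi\ge0$. Then choose $\theta$ with $\rho_0=(|\xi|/GW+\nu)/\theta\in(\frac14,\frac12]$. If $|w_i-\bar w_i|>1/(8n)$ for some $i<n$, that split gives the required decrease. Otherwise (7) shows inductively that $w_i=\rho_i$ and $|\rho_i-\rho_0|\le i/(8n)$. Then $b=\rho_n/2\ge1/16$, and the extraction gives it. ∎

### A.4 Choosing the guess

Suppose that $|Az|\le\beta_r$, where $r\le R$. Set $S_0=0$. Given $S_t$, let $h_t=\alpha\sinh S_t$. Let $\phi_t$ and $\bar\kappa_t$ be the averages of $\sigma w$ and of $\kappa$ over the standard cuts for the guess $h_t$.

Obtain $S_{t+1}$ by clipping $S_t+\phi_t/\sqrt N$ to the interval with endpoints $\pm\operatorname{arcsinh}(\beta_r/\alpha)$. These updates are formulas. The numbers $\bar\kappa_t$ are used only in the analysis.

**Lemma 9.** *Put $\mathcal E=e^2\big((\Sigma+2)(\|Az\|+\alpha)+\sqrt N\,\nu\|W\|\big)$. Then*

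$$\frac1N\sum_{t<N}\bar\kappa_t\le\frac{\mathcal E}{\sqrt N},\qquad\text{and}\qquad\|h_t\|\le3\mathcal E\ \text{ for }t<N.$$

*Proof.* Let $S^*=\operatorname{arcsinh}(Az/\alpha)$, and define pointwise

$$\Psi(S)=\alpha\big(\cosh S-\cosh S^*-(S-S^*)\sinh S^*\big)\ge0.$$

This is convex and minimized at $S^*$, so clipping does not increase it. Also $\Psi(0)\le\Sigma|Az|$. Applying $e^x\le2(e^x-1-x)+2$ with $x=\pm(S-S^*)$ gives

$$\alpha\cosh S\le2\Psi(S)+2(|Az|+\alpha).\tag{8}$$

As $|\phi_t|\le1$, Taylor's formula gives

$$\Psi(S_{t+1})\le\Psi(S_t)-\frac{\phi_t(Az-h_t)}{\sqrt N}+\frac{\alpha\cosh S_t}{N}.$$

Let $X_t=\|\Psi(S_t)\|+N^{-1/2}\sum_{j<t}\bar\kappa_j$. Integrating, and using (8) and $\bar\kappa_j\ge0$, we get

$$X_{t+1}\le\Big(1+\frac2N\Big)X_t+\frac{2(\|Az\|+\alpha)}N+\frac{\nu\|W\|}{\sqrt N}.$$

Hence $X_t\le\mathcal E$ for $t\le N$. This gives the first claim, and with (8) the second. ∎

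### A.5 Proof of Lemma 6

The formula $\mathsf{Half}$ runs rounds $r=0,\dots,R-1$. In each round it draws a uniform $t\in\{0,\dots,N-1\}$ and an independent uniform move. It applies that move to every part, using the part's own guess $h_t$. At the end it returns $u$.

*Depth and tameness.* There are at most $2^R$ parts, and every weight is at least $4^{-R}$. Suppose that $|Az|\le\beta_r$ at the start of round $r$, as holds for $r=0$. Then $|h_t|$, $|\psi_i|$ and $c_i$ are at most $\beta_r$. So $|z|\le\mu\beta_r$ and $|z^w|\le6\mu\beta_r$, and every new part satisfies $|Az|\le\beta_{r+1}$.

The denominators $c_iGW$ are at least $2^{-3q}4^{-R}$. The formula is therefore $\exp(q^{O(1)})$-tame, and its depth is $q^{O(1)}$.

*Defect.* Summing over parts gives $\sum\|Az\|\le\|f\|+\mathcal D$, $\;\sum\alpha\le\nu$ and $\sum\|W\|\le1$. Thus

$$\sum\mathcal E=O\big(\Sigma(\|f\|+\mathcal D)+\sqrt N\,\nu\big).\tag{9}$$

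For large enough $C_0$, Lemmas 8(i) and 9 give

$$E\mathcal D_{r+1}\le E\mathcal D_r+\frac{\|f\|+E\mathcal D_r}{8R}+O(\mu\nu).$$

Since $\mathcal D_0=0$ and $e^{1/8}-1<1/7$, for all $r\le R$ we have

$$E\mathcal D_r\le\tfrac17\|f\|+O(R\mu\nu).\tag{10}$$

*Remaining weight.* Take $q$ large enough that $R\mu\nu\le1$. Where $|\xi|>2^{q-3}GW$, we have $W\le8\nu|\xi|$. Also $\|\xi\|\le\mu(\|Az\|+\|h_t\|)\le4\mu\mathcal E$. By (9), (10) and $|f|\le2$, such points contribute $O(\mu\sqrt N\nu)$ to $E\mathcal W_r$.

By Lemma 8(ii), round $r$ therefore decreases the expectation of $\int|f|\sum\Phi(W)\,d\pi$ by at least

$$\frac{E\mathcal W_r-O(\mu\sqrt N\nu)}{128n^2M}.$$

This integral is nonnegative, and is initially at most $(1+\log\mu)\|f\|\le q\|f\|$. The sequence $\mathcal W_r$ is nonincreasing. Summing over the $R=512n^2Mq$ rounds gives

$$E\mathcal W_R\le\tfrac14\|f\|+O(\mu\sqrt N\nu).$$

With (6) and (10), this yields $E\|f-u\|\le\frac12\|f\|+O(\mu\sqrt N\,2^{-q})$. Since $N=q^{O(1)}$, a choice $q=O(L)$ makes the last term at most $\varepsilon_0/4$. ∎

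## Appendix B. Proof of Theorem 5

A *block sequence* is a list of nonempty finite sets of integers, each lying entirely below the next. We use the finite form of the Milliken–Taylor theorem [8, 11], which follows from the infinite form by compactness.

**Milliken–Taylor theorem.** *Given positive integers $j_0,r,M$, the following holds for all large enough $N$. Color the block sequences in $\{1,\dots,N\}$ of length at most $j_0$ with $r$ colors. Then there is a block sequence $b_1,\dots,b_M$ in $\{1,\dots,N\}$ such that, among block sequences of length at most $j_0$ whose members are unions of the $b_i$, the color depends only on the length.*

Let $n=\lfloor\log_6(1/(8\epsilon))\rfloor$ and

$$Q=\Big\lfloor\tfrac1{10}\big(16(n+1)2^{-n}\big)^{-n}\Big\rfloor=\exp\big(\Omega(\log^2(1/\epsilon))\big).$$

We show that $Q$ calls do not suffice. Below, $o(1)$ refers to $h\to0$ with $n$ and $Q$ fixed. It is uniform over algorithms, horizons and holding times.

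### B.1 The instances

Let $B=\lceil1/h\rceil$ and $d=\lceil h^{-2}\rceil$. Start the chain of Section 5.1 at $(n,s)$. At each surviving step, append an independent uniform letter from $\{1,\dots,B\}$ to a *word*, initially empty. Force killing at the step after the word reaches length $d$.

Give each nonempty word $w$ a *holding time* $\lambda(w)\ge1$, the same for both signs $s$. On reaching $w$, the process stays there for $\lambda(w)$ dates before its next step. We will have $\sum_w\lambda(w)<T$.

Holding does not change the optimal value, and forced killing changes it by $o(1)$. By Lemma 4, for small $h$ an $\epsilon$-accurate estimate determines $s$.

To hide the steps, add to the underlying history an extra uniform letter at every date. Assign independent uniform tags in $[0,1]$ to the finitely many underlying histories. Let $Y_t$ consist of the current tag and the current reward. Each choice of distinct tags defines an instance with the value just described. Outside its support, let the simulator return a fixed dummy continuation.

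Average over the tags. Almost surely, the only histories in the support that the algorithm can name are prefixes of trajectories it has seen. Except with probability $Q^2/B=o(1)$, all new tags it receives are fresh uniform numbers, which it could have generated itself.

We may therefore assume that the algorithm makes exactly $Q$ calls of the following kind. It names the root, or a date before killing on an earlier trajectory. It learns only the killing date and final reward of a fresh continuation. It then guesses $s$, and is correct with probability at least $2/3-o(1)$ for each sign.

### B.2 Patterns

The words visited so far form a tree. Call a word *exposed* if it is the root, the last word of a trajectory, or the starting word of a call. The remaining words form paths, called *segments*. The segments and the exposed non-root words are the *pieces*.

A call is *regular* if it starts at an exposed word, or at the first or last word of a segment. A response is *regular* if it leaves its starting word by an unused letter and visits at least $Q+4$ new words. All responses are regular with probability $1-o(1)$.

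As long as everything is regular, segments are unbranched and contain at least three words, and there are at most $3Q$ pieces. In the lexicographic order of words, different pieces do not interleave.

The *pattern* of a regular run lists three items for each call:

- its starting position relative to the current pieces;
- its final reward;
- the rank of its first letter among those used so far at the starting word.

The number of patterns is bounded in terms of $Q$. A pattern determines the pieces and their order. Together with the total holding time of each piece, it determines all killing dates and the dates occupied by each piece.

We define two kinds of functions of these holding times. In both, the algorithm is fed the responses prescribed by a pattern $\mathfrak s$, and the probability is over its own randomness only.

- If $\mathfrak s$ has $Q$ calls, $p_{\mathfrak s}$ is the probability that the algorithm places its calls as prescribed and guesses $+1$.
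- If $\mathfrak s$ has fewer calls and $S$ is a segment, divide $S$ into three consecutive pieces, each with its own holding time. Then $p_{\mathfrak s,S}$ is the probability that the algorithm follows $\mathfrak s$ and starts its next call in the middle piece.

These functions are defined for any positive integer arguments with sum less than $T$. List the arguments in the order of the pieces. There are at most $3Q+2$ of them.

### B.3 Choosing the holding times

Color a block sequence $(s_1,\dots,s_j)$ in $\{1,\dots,T-1\}$ by the list of numbers $\lfloor p(|s_1|,\dots,|s_j|)/h\rfloor$, over all the above functions $p$ with $j$ arguments. The number of colors is bounded independently of $T$ and of the algorithm.

For large $T$, the Milliken–Taylor theorem gives one block for each nonempty word of length at most $d$. Assign the blocks in lexicographic order, and let $\lambda(w)$ be the size of the block of $w$.

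The pieces of any regular run now correspond to a block sequence of unions of these blocks. On all such sequences, each function $p$ takes values in a single interval $[c_p,c_p+h]$, with $0\le c_p\le1$.

Consider $p=p_{\mathfrak s,S}$. Put four consecutive blocks, of sizes $l_1,\dots,l_4$, in the position of $S$, and keep the other arguments fixed. The responses depend on these four sizes only through their sum. Hence

$$p(l_1,\,l_2+l_3,\,l_4)=p(l_1,\,l_2,\,l_3+l_4)+p(l_1+l_2,\,l_3,\,l_4).$$

It follows that $c_p+h\ge2c_p$, so $p\le2h$ on all these sequences.

Apply this with $S$ divided into its first word, its interior and its last word. Summing over patterns and segments shows that all calls are regular with probability $1-o(1)$.

### B.4 Completing the proof

For a pattern $\mathfrak s$ with $Q$ calls, place the calls as it prescribes. Let $\nu_s(\mathfrak s)$ be the probability, under sign $s$, that all responses are regular and agree with $\mathfrak s$. The algorithm's randomness is independent of the simulator's. Writing $c_{\mathfrak s}$ for $c_{p_{\mathfrak s}}$, we therefore have

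$$P_s(\text{guess}=+1)=\sum_{\mathfrak s}c_{\mathfrak s}\,\nu_s(\mathfrak s)+o(1).\tag{11}$$

With probability $1-o(1)$, no continuation is killed by force, and none changes state during its first or last $Q+2$ steps. Each exposed word then has the same state as the root or as the last word of some trajectory, and the pattern specifies which one. The letters are independent of the states. Consequently

$$\nu_s(\mathfrak s)=\omega(\mathfrak s)\,\mathcal L_{\mathfrak s}(n,s)+o(1).$$

Here $\omega(\mathfrak s)$ is the probability of the prescribed letter ranks, which does not depend on $s$. The function $\mathcal L_{\mathfrak s}$ is a likelihood as in Lemma 5, on a tree with $Q$ non-root vertices.

By the choice of $Q$, that lemma gives $\mathcal L_{\mathfrak s}(n,+1)\le e^{1/10}\mathcal L_{\mathfrak s}(n,-1)$. Substituting in (11),

$$\tfrac23-o(1)\le P_{+1}(\text{guess}=+1)\le e^{1/10}P_{-1}(\text{guess}=+1)+o(1)\le\tfrac13e^{1/10}+o(1).$$

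This is false for small enough $h$. Fix such an $h$, and let $T_0(\epsilon)$ be the horizon required in B.3. ∎
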